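\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\check{\mathfrak g}}
\newcommand{\treg}{\mathfrak t^{\rm reg}}
\newcommand{\Olog}{\Omega^1_X(\log D)}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
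\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Gr}{Gr}

\title[Surface groups and the Peterson variety]{On spaces of surface group representations and the Peterson variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi_g$ be the fundamental group of a closed oriented surface of genus $g$, and let $G$ be a compact connected semisimple Lie group of rank $l$. We identify the complex homology of each component of $\Hom(\pi_g,G)$ with the coherent cohomology of a vector bundle on the Peterson variety of the Langlands dual group. The variety is independent of $g$. Up to a line bundle which records the component, the vector bundle is the $g$-th tensor power of the one which computes the homology of commuting pairs. An equivariant version gives a complete set of relations for the equivariant cohomology ring. We deduce that the total Betti number of $\Hom(\pi_g,G)$ has order of growth exactly $g^{l/2}4^{lg}$, and that equivariant classes vanish on $\Hom(\pi_g,G)$ above degree $g(\dim G+l)$.
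\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A commuting pair in a compact Lie group $G$ is a representation of the fundamental group of a surface of genus one. Cohen and Stafa \cite{CS} described the homology of spaces of commuting elements in terms of a maximal torus and its Weyl group. They left open whether these spaces have any bearing on the representation varieties of other Riemann surfaces. This paper answers that question for homology with complex coefficients.

In genus at least two most representations do not factor through a torus, so Weyl group invariants no longer suffice. Their place is taken by a vector bundle $\cE$ of logarithmic differential forms on the Peterson variety $P$, a projective variety whose dimension is the rank of $G$. For simply connected $G$, the sections of $\cE$ form the homology of the space of commuting pairs, and the main theorem reads
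\[
H_*(\Hom(\pi_g,G);\C)\;\cong\;H^*(P,\cE^{\otimes g})\qquad\text{for all } g\geq 1 .
\]
Thus adding a handle to the surface amounts to tensoring with $\cE$. The variety $P$ is the central fibre of a family, and the same formula on the whole family computes equivariant cohomology. Questions about the topology of $\Hom(\pi_g,G)$ for all $g$ become questions about tensor powers of one bundle on one variety, and two such questions are settled below.

Precise statements are collected in the next section.

\section{Summary of results}

The spaces $\Hom(\Z^n,G)$ were studied systematically by Adem and Cohen \cite{AC}. The rational cohomology of the identity component is known from the work of Baird \cite{Baird}, Cohen--Stafa \cite{CS} and Ramras--Stafa \cite{RS}. Recent papers treat the equivariant cohomology ring for commuting pairs of matrices \cite{Gr} and the torsion primes \cite{GH}.

In higher genus, Atiyah and Bott \cite{AB} found generators for the \emph{equivariant} cohomology of $\Hom(\pi_g,G)$ and a recursion for its Poincar\'e series. The recursion was solved by Laumon and Rapoport \cite{LR}. For vector bundles of coprime rank and degree, the ring was determined by Kirwan \cite{Ki}, Jeffrey--Kirwan \cite{JK} and Earl--Kirwan \cite{EK}. In contrast with commuting pairs, the equivariant cohomology is generally not free over $H^*(BG)$, so its Poincar\'e series does not give the ordinary homology. Results on ordinary homology in all degrees, as far as we know, concern groups of rank one \cite{Ne,CLM}.

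Throughout, coefficients are complex and $G$ is compact, connected and semisimple of rank $l\geq1$. Groups with a central torus are treated in Section \ref{sec:unitary}. Let $T$ be a maximal torus, $\ft$ its complexified Lie algebra, and $W$ the Weyl group. Let $\alpha_i$, $i\in I=\{1,\dots,l\}$, be the simple roots and $Q^\vee$ the coroot lattice. Let $\rho$ and $\rho^\vee$ be the half sums of the positive roots and coroots. Write $\lambda\leq\mu$ if $\mu-\lambda$ is a non-negative rational combination of the $\alpha_i^\vee$. Put
\[
R=\C[\ft]=H^*(BT),\qquad A=R^W=H^*(BG)=\C[f_1,\dots,f_l],\qquad \deg f_i=2d_i .
\]

\begin{defn}
Fix $g\geq1$ and $c\in\pi_1(G)$. Let $Y$ be the component of $\Hom(\pi_g,G)$ whose flat bundles have topological type $c$. Let $\Lambda$ be the coset of $Q^\vee$ in the cocharacter lattice of $T$ which represents $c$. Let $\lambda_c$ be the unique element of $\Lambda$ of the form
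\[
\lambda_c=-\sum_i\epsilon_i\alpha_i^\vee,\qquad 0\leq\epsilon_i<1 .
\]
For the component of the trivial representation, $\lambda_c=0$.
\end{defn}

Let $\check G$ be the simply connected complex group whose roots are the coroots of $G$. Let $\fg$ be its Lie algebra, and $B$ the standard Borel subgroup, with Lie algebra $\fb$. Choose a principal $\mathfrak{sl}_2$-triple $(n_+,2\rho,n_-)$ in $\fg$, and let $\fc=n_-+\ker({\rm ad}\,n_+)$ be the Kostant slice. An invariant bilinear form identifies $\fc$ with $\ft/W={\rm Spec}\,A$.

\begin{defn}
Let $\fm\subset\fg$ be the sum of $\fb$ and the negative simple root spaces. Define
\[
X=\{(v,\gamma B)\in\fc\times\check G/B\ :\ \Ad(\gamma^{-1})v\in\fm\}.
\]
The \emph{Peterson variety} $P$ is the fibre of $X\to\fc$ over $n_-$. Let $D_i\subset X$ be the locus where the component of $\Ad(\gamma^{-1})v$ in the $i$-th negative simple root space vanishes, and put $D=\bigcup_iD_i$. For a coweight $\lambda$ of $G$, let $\cO(\lambda)$ be the line bundle on $X$ whose sections are the functions with $s(v,\gamma b)=\lambda(b)s(v,\gamma)$ for $b\in B$.
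\end{defn}

The variety $X$ is B\u alibanu's partial compactification of the universal centralizer \cite{Bal2}. It is smooth of dimension $2l$, and $D$ has simple normal crossings. The group $\C^\times$ acts on $X$ and on each $\cO(\lambda)$ by
\[
\tau\cdot(v,\gamma)=\big(\tau^2\Ad(\tau^{2\rho})v,\ \tau^{2\rho}\gamma\tau^{-2\rho}\big).
\]
A section has \emph{weight} $w$ if pullback by $\tau$ multiplies it by $\tau^w$. Thus $f_i$ has weight $2d_i$. Equivariant sheaves are graded by weight, apart from the following shifts.

\begin{defn}
Let
\[
\cE=\bigoplus_{p=0}^{2l}\Omega^p_X(\log D),\qquad \cF=\cE^{\otimes g}\otimes\cO(\lambda_c),
\]
where a $p$-form of weight $w$ in $\cE$ is given degree $w-p-\dim G$. A subscript on a cohomology group denotes its part of the indicated degree.
\end{defn}

\begin{thm}\label{thm:main}
For every $G$, $g$ and $c$ there are isomorphisms
\[
H_n(Y;\C)\cong\bigoplus_{i=0}^{l}H^i(P,\cF|_P)_{-n-i}.
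\]
\end{thm}

This is deduced from an equivariant statement, in which $G$ acts by conjugation.

\begin{thm}\label{thm:equivariant}
The complex $\RHom_A(R\Gamma(X,\cF),A)$ has cohomology only in degree zero, and this cohomology is isomorphic to $H_G^*(Y)$ as a graded $A$-module.
\end{thm}

\begin{ex}
Take $g=1$ and $c$ trivial. Then $H^*_G(Y)$ is free over $A$ by \cite{Baird}, so $\cE|_P$ has no higher cohomology. Theorem \ref{thm:main} identifies $H^0(P,\cE|_P)$ with the module of coinvariants $(H_*(G/T)\otimes H_*(T^2))_W$ which appears in \cite{Baird,CS}.
\end{ex}

The proof also determines the ring $H_G^*(Y)$. Give the surface $\Sigma$ a complex structure, and let $\cB$ be the stack of holomorphic $G_\C$-bundles of type $c$ on it. Then $H=H^*(\cB)$ is an explicit free graded commutative $A$-algebra, and $H^*_G(Y)$ is a quotient of it. For $d\in\Lambda$ let $\res_d$ be restriction to the $T_\C$-bundles of degree $d$. It is given by the formula \eqref{eq:res}. Let $\cB^{\leq\kappa}$ be the open substack of bundles with Harder--Narasimhan type at most $\kappa$. The general fibre of $X\to\fc$ is a toric variety, so a section $s$ of $\cO(\kappa)$ has a Laurent expansion $\sum_es_ez^e$, whose coefficients are functions on the regular set $\treg\subset\ft$.

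\begin{thm}\label{thm:relations}
Let $\kappa=2n\rho^\vee$ with $n$ sufficiently large, and let
\[
K_\kappa=\{h\in H\ :\ \res_d h=0\text{ for all }d\in\Lambda\cap\conv(W\kappa)\}.
\]
\begin{enumerate}
\item $H^*(\cB^{\leq\kappa})=H/K_\kappa$, and this is a free $A$-module of finite rank.
\item For each section $s$ of $\cO(\kappa)$ there is a unique operator $T_s$ on $H$ with $\res_d\circ\, T_s=\sum_es_e\res_{d+e}$ for all $d$. If $s_1,\dots,s_r$ are homogeneous sections without common zero, then
\[
H_G^*(Y)=H\big/\big(T_{s_1}K_\kappa+\dots+T_{s_r}K_\kappa\big).
\]
\end{enumerate}
\end{thm}

A weight basis for the sections of $\cO(\kappa)$ on $\check G/B$ supplies such $s_1,\dots,s_r$. The last two results make no reference to the dual group.

\begin{thm}\label{thm:growth}
There are constants $0<C_1<C_2$, depending only on $G$, such that for all $g$ and $c$,
\[
C_1\,g^{l/2}\,4^{lg}\ \leq\ \dim H_*(Y;\C)\ \leq\ C_2\,g^{l/2}\,4^{lg}.
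\]
\end{thm}

\begin{thm}\label{thm:vanishing}
The $A$-module $H^*_G(Y)$ is generated in degrees at most $g(\dim G+l)$. In particular, $H^n_G(Y)\to H^n(Y)$ is zero for $n>g(\dim G+l)$.
\end{thm}

For comparison, $Y$ has dimension $(2g-1)\dim G$ when $g\geq2$. The bound cannot be lowered below $g\dim G$, since $G^g$ is an equivariant retract of the trivial component.

\begin{rmk}
Several ideas used here come from elsewhere. In genus zero, the identification of the equivariant homology of the affine Grassmannian with functions on $X\setminus D$ is due to Bezrukavnikov, Finkelberg and Mirkovi\'c \cite{BFM}, following Ginzburg and Peterson. Cohomology with coefficients in the $g$-th tensor power of the bundle of forms is the state space of Rozansky and Witten \cite{RW}, and Teleman \cite{Te2} explained the role of the universal centralizer in gauge theory. Using the compactification $X$ to single out one fibre of the commutator map was suggested by the coherent--constructible correspondence for tori \cite{FLTZ}. Langlands' lemma was applied to the Atiyah--Bott recursion in \cite{LR}, and the weight argument in Proposition \ref{prop:support} follows \cite{Te1}.
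\end{rmk}

\begin{rmk}
For $l=1$, Theorem \ref{thm:main} gives closed formulas for all Betti numbers; see Section \ref{sec:SU2}. For $l\geq2$ we do not obtain closed formulas for the individual Betti numbers. Nothing is claimed about torsion.
\end{rmk}

\section{The Atiyah--Bott stratification}\label{sec:AB}

The first three paragraphs recall results of \cite{AB}; see also \cite{LR,HS}. Fix a base point $p\in\Sigma$.

\subsection*{Generators}
Each $f\in A$ gives a characteristic class of the universal bundle on $\cB\times\Sigma$. Its K\"unneth components are $f$ itself, odd classes $\psi_{f,a},\psi'_{f,a}$ for $1\leq a\leq g$, and an even class $\varphi_f$. The $A$-algebra $H$ is freely generated by the classes $\psi,\psi',\varphi$ belonging to $f_1,\dots,f_l$. These have degrees $2d_i-1$, $2d_i-1$ and $2d_i-2$.

Let $x_1,\dots,x_l$ be a basis of the characters of $T$. The stack of $T_\C$-bundles of degree $d$ has cohomology $R\otimes\bigwedge[\theta_{k,a},\theta'_{k,a}]$, where the $\theta$'s are the odd K\"unneth components of the $x_k$. With the signs of $\psi'$ and $\theta'$ suitably normalized, Taylor's formula gives
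\begin{equation}\label{eq:res}
\begin{gathered}
\res_d\psi_{f,a}=\sum_k\partial_kf\;\theta_{k,a},\qquad
\res_d\psi'_{f,a}=\sum_k\partial_kf\;\theta'_{k,a},\\
\res_d\varphi_f=\partial_df+\sum_{a,k,m}\partial_k\partial_mf\;\theta'_{m,a}\theta_{k,a}.
\end{gathered}
\end{equation}
Here $\partial_d$ is the derivative in the direction $d\in\ft$. All of this also holds in genus zero. Write $H^{(0)}$ for the ring $H$ in genus zero with $c$ trivial.

\subsection*{Flat bundles}
The semistable locus $\cB^{ss}$ is homotopy equivalent over $BG$ to the Borel construction of $Y$ \cite{AB,Ra}. Hence $H_G^*(Y)=H^*(\cB^{ss})$.

\subsection*{Strata}
For $J\subset I$ let $L_J$ be the standard Levi subgroup, with associated data $\Phi_J$, $W_J$, $\rho_J$, $\rho_J^\vee$. Let $V_J$ be the rational span of the $\alpha_j^\vee$ for $j\in J$, and put $m_J=|\Phi^+\setminus\Phi_J|$. Let $2d_1^J,\dots,2d_l^J$ be the degrees of the generators of $A_J=R^{W_J}$. Exactly $l-|J|$ of the $d^J_i$ equal $1$.

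A \emph{type} is a pair $(J,\nu)$ with $\nu\in\Lambda+V_J$ and $\alpha_j(\nu)=0$ for $j\in J$. The set $\Lambda\cap(\nu+V_J)$ is then a coset of the coroot lattice of $L_J$, so it labels a component of the stack of $L_J$-bundles. This component has Poincar\'e series
\[
B_J=\frac{\prod_i(1+t^{2d_i^J-1})^{2g}}{\prod_i(1-t^{2d^J_i})\prod_{d_i^J>1}(1-t^{2d_i^J-2})}.
\]
Let $S(J,\nu)$ be the Poincar\'e series of its semistable locus, and put
\[
\delta(J,\nu)=2\langle\rho-\rho_J,\nu\rangle+(g-1)m_J .
\]
Say that a type $(J',\nu')$ \emph{refines} $(J,\nu)$ if $J'\subset J$, $\nu'\in\nu+V_J$, and $\alpha_j(\nu')>0$ for $j\in J\setminus J'$. The refinements index the Harder--Narasimhan strata of the component. The stratification is perfect, so
\begin{equation}\label{eq:AB}
t^{2\delta(J,\nu)}B_J=\sum_{(J',\nu')\text{ refining }(J,\nu)}t^{2\delta(J',\nu')}S(J',\nu').
\end{equation}
The stack $\cB$ corresponds to $(I,0)$. Restriction from $\cB$ to $\cB^{ss}$ or to $\cB^{\leq\kappa}$ is surjective in cohomology. The Poincar\'e series of $\cB^{\leq\kappa}$ is the part of the sum \eqref{eq:AB} with $\nu'\leq\kappa$.

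\medskip
For a type $(J,\nu)$, let $\fl\nu$ be the unique element of $\Lambda$ such that $\nu-\fl\nu$ is a combination of the $\alpha_j^\vee$, $j\in J$, with coefficients in $[0,1)$. For the type $(I,0)$ this element is $\lambda_c$.

\begin{lemma}\label{lem:Langlands}
The set $\Lambda\cap(\nu+V_J)$ is the disjoint union, over all refinements $(J',\nu')$ of $(J,\nu)$, of the sets
\[
\fl{\nu'}-\sum_{j\in J'}\N\,\alpha_j^\vee,\qquad \N=\{0,1,2,\dots\}.
\]
If $d$ lies in the set indexed by $\nu'$, then $\nu'$ is the least $L_J$-dominant element of $\nu+V_J$ which is $\geq d$.
\end{lemma}

\begin{proof}
Langlands' lemma \cite[Appendix A]{DG} states that each $d$ can be written uniquely as an $L_J$-dominant element $\nu'$ minus a non-negative combination of those $\alpha_j^\vee$, $j\in J$, with $\alpha_j(\nu')=0$. It also states that $\nu'$ has the minimality property above. Now restrict to $d\in\Lambda$.
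\end{proof}

\begin{lemma}\label{lem:Hecke}
Let $\kappa=2n\rho^\vee$. Suppose that functions $s_e\in\C[\treg]$, indexed by $e\in Q^\vee\cap\conv(W\kappa)$, satisfy $\sum_es_e\res_e(h)\in A$ for all $h\in H^{(0)}$. Then there is an operator $T_s$ on $H$ with $\res_d\circ\, T_s=\sum_es_e\res_{d+e}$. It carries classes vanishing on $\cB^{\leq\kappa}$ to classes vanishing on $\cB^{ss}$.
\end{lemma}

\begin{proof}
The ring $H^{(0)}$ is the $G$-equivariant cohomology of the neutral component of the affine Grassmannian \cite{PS}, and $\res_e$ is restriction to the fixed point $e$. The Schubert variety $\Gr^{\leq\kappa}$ has fixed points $Q^\vee\cap\conv(W\kappa)$. Its equivariant cohomology is a free $A$-module and a quotient of $H^{(0)}$. Therefore $\sum_es_e\res_e$ descends to an $A$-linear map $\sigma:H^*_G(\Gr^{\leq\kappa})\to A$.

Consider the stack of bundles $E\in\cB$ together with a modification $E'$ at $p$ of type at most $\kappa$. It is a $\Gr^{\leq\kappa}$-bundle over $\cB$, so by the Leray--Hirsch theorem its cohomology is $H\otimes_AH_G^*(\Gr^{\leq\kappa})$. Define $T_sh$ by pulling $h$ back along $E'$ and applying $1\otimes\sigma$. If $E$ is a $T_\C$-bundle of degree $d$, the fixed point $e$ gives the bundle $E(e\cdot p)$ of degree $d+e$. This proves the formula for $\res_d\circ\, T_s$.

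It remains to see that the type $\nu$ of $E'$ is at most $\kappa$ when $E$ is semistable. Let $U$ be an irreducible representation of $G$ with highest weight $\omega$. The associated vector bundle $E_U$ is semistable of degree zero, and $E'_U\subset E_U(\langle\omega,\kappa\rangle p)$. The canonical reduction of $E'$ gives a subbundle of $E'_U$ of slope $\langle\omega,\nu\rangle$. Hence $\langle\omega,\nu\rangle\leq\langle\omega,\kappa\rangle$ for all dominant $\omega$.
\end{proof}

\section{The Peterson family}\label{sec:X}

For $J\subset I$ put
\[
X_J=\bigcap_{i\notin J}D_i,\qquad Z_J=X_J\setminus\bigcup_{j\in J}D_j,\qquad Z=Z_I=X\setminus D .
\]
We use the following known facts \cite{Ko63,Ko96,DPS,Bal1,Bal2}.

\begin{itemize}
\item[(X1)] The map $\check G\times\fc\to\fg$, $(\gamma,v)\mapsto\Ad(\gamma^{-1})v$, is smooth. Hence the equations of $X$ and of the $D_i$ are transverse, and $X_J$ is smooth of dimension $l+|J|$. The equation of $D_i$ is a section of $\cO(\alpha_i^\vee)$ of weight zero, so $\cO(\alpha_i^\vee)=\cO(D_i)$. The bundle $\cO(\lambda)$ is ample when $\lambda$ is regular dominant.

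\item[(X2)] The map $Z\to\fc$ is the commutative group scheme of centralizers in the adjoint group, with unit section $\gamma=1$. It acts on $X$. Its fibre $Z\cap P$ is a vector group. The gradients of $f_1,\dots,f_l$ form a basis of its Lie algebra at every point of $\fc$. The gradient of $f\in A$ gives a vector field $\xi_f$ on $X$, which is tangent to the fibres and to the $D_i$, and which acts on each $\cO(\lambda)$.

\item[(X3)] After base change to $\treg$, the family $X$ is the product of $\treg$ with the toric variety of the fan of Weyl chambers, and $D$ is the toric boundary. There $\Olog$ has the basis $dx_k$, $d\log z_k$, where the characters $z_k$ are dual to the $x_k$. The sections of $\cO(\lambda)$ over $Z$ have a basis of monomials $z^d$, $d\in\lambda+Q^\vee$, which equal $1$ on the unit section and satisfy $\xi_fz^d=(\partial_df)z^d$. For regular dominant $\lambda$, the sections over $X$ are spanned by the $z^d$ with $d\in\conv(W\lambda)$.

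\item[(X4)] The fixed points of $\C^\times$ are the points $y_J=(n_-,w_0w_JB)\in Z_J$, where $w_0$ and $w_J$ are the longest elements of $W$ and $W_J$. The set $C_J=P\cap Z_J$ is an affine cell, all of whose points tend to $y_J$ as $\tau\to\infty$.
\end{itemize}

\begin{lemma}\label{lem:weights}
The bundle $\Olog$ has trivial determinant, and its weights at $y_J$ are $2d_i^J$ and $2-2d_i^J$ for $1\leq i\leq l$. The fibre of $\cO(\lambda)$ at $y_J$ has weight $-4\langle\rho-\rho_J,\lambda\rangle$. Consequently the fibre of $\cE$ at $y_J$ has graded dimension
\begin{equation}\label{eq:fibre}
t^{-\dim G}\prod_i(1+t^{2d_i^J-1})(1+t^{1-2d_i^J})=t^{-2m_J}\prod_i(1+t^{1-2d_i^J})^2 .
\end{equation}
\end{lemma}

\begin{proof}
The equations of $X$ and of the $D_i$ together form the class of $\Ad(\gamma^{-1})v$ in $\fg/\fb$. The conormal and residue sequences therefore give
\begin{equation}\label{eq:K}
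[\Olog]=[\Omega^1_\fc]+(1-q)[\Omega^1_{\check G/B}]+l
\end{equation}
in equivariant $K$-theory, where $q$ has weight $2$. Taking determinants proves the first assertion.

At $y_J$, the bundle $\Omega^1_{\check G/B}$ has character $\sum_\beta q^{{\rm ht}(w_J\beta)}$, summed over the positive coroots $\beta$. The element $w_J$ carries the positive coroots of $L_J$ to the negative ones and permutes the other positive coroots. Kostant's relation between heights and exponents \cite{Ko59} is
\[
(1-q)\sum_\beta q^{{\rm ht}\,\beta}=lq-\sum_iq^{d_i}.
\]
Apply it to $G$ and to $L_J$. Then \eqref{eq:K} becomes $\sum_i(q^{d_i^J}+q^{1-d_i^J})$.

The weight of $\cO(-D_i)$ at $y_J$ is $2+2\,{\rm ht}(w_J\alpha_i^\vee)=4\langle\rho-\rho_J,\alpha_i^\vee\rangle$. The formula for $\cO(\lambda)$ follows by linearity.
\end{proof}

For a graded $A$-module $N$, write $N^\vee$ for the graded dual $\Hom_A(N,A)$.

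\begin{lemma}\label{lem:free}
Let $\cV$ be a $\C^\times$-equivariant vector bundle on $X_J$. Put $N=\Gamma(Z_J,\cV)$ and $N_n=\Gamma(X_J,\cV(2n\rho_J^\vee))$.
\begin{enumerate}
\item $X$ is flat over $\fc$, the fibre $P$ is reduced and irreducible, and $Z_J$ is affine.
\item For large $n$ the bundle $\cV(2n\rho^\vee_J)$ has no higher cohomology, and $N_n$ is a finitely generated free $A$-module and a direct summand of $N_{n+1}$. Moreover $N=\bigcup_nN_n$.
\item If $\ch(t)$ is the graded dimension of $\cV$ at $y_J$, then $N^\vee$ is free with Hilbert series
\[
\frac{t^{-2m_J}\ch(t^{-1})}{\prod_i(1-t^{2d^J_i})\prod_{d_i^J>1}(1-t^{2d_i^J-2})}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On $X_J$ the element $\Ad(\gamma^{-1})v$ lies in the standard parabolic subalgebra of type $J$. The invariants of its Levi component define a projective equivariant map $X_J\to{\rm Spec}\,A_J$. This map is smooth on $Z_J$, by (X1) and Kostant's theorem for the Levi subalgebra. Hence $C_J$ is smooth of dimension $|J|$. By Lemma \ref{lem:weights} and (X4), its coordinate ring is polynomial on generators of weights $2-2d_i^J$ with $d_i^J>1$.

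The central fibre of $X_J\to {\rm Spec}\,A_J$ is the union of the cells $C_{J'}$ with $J'\subset J$, so it has dimension $|J|$. The $\C^\times$-action contracts the base, so no fibre is larger. The map is therefore flat. Its central fibre is Cohen--Macaulay and contains $C_J$ as a smooth dense open subset, so it is reduced and irreducible.

A regular element lies in only finitely many parabolic subalgebras. So the image of $X_J$ in the product of $\fc$ with the partial flag variety of type $J$ is finite over $\fc$, and hence affine. The bundle $\cO(2\rho^\vee-2\rho_J^\vee)$ is pulled back from this image. Thus $\cO(2\rho_J^\vee)$ is ample on $X_J$. It is the bundle of an effective divisor with support $X_J\setminus Z_J$. This proves (1), and shows that $N=\bigcup_n N_n$.

For large $n$, Serre vanishing shows that $N_n$ is free over $A_J$ and that its formation commutes with base change. The map $N_n\to N_{n+1}$ is injective modulo the augmentation ideal, because $C_J$ is dense in the reduced central fibre. So it is split injective. Since $A_J$ is free over $A$, this proves (2).

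Finally, a homogeneous basis of $\Gamma(C_J,\cV)$ lifts to an $A_J$-basis of $N$, and the degrees of its members tend to $-\infty$. The module $A_J^\vee$ has Hilbert series $t^{-2m_J}/\prod_i(1-t^{2d_i^J})$, by Poincar\'e duality for $G/L_J$. This gives (3).
\end{proof}

For an equivariant coherent sheaf $\cV$ on $X$, put
\[
\DD(\cV)=\RHom_A(R\Gamma(X,\cV),A).
\]

\begin{lemma}\label{lem:onto}
If $\cV$ is an equivariant vector bundle on $X$, then $\DD(\cV)$ lies in cohomological degrees $\leq0$, and
\[
H^{-i}(\DD(\cV)\otimes^L_A\C)=H^i(P,\cV|_P)^*.
\]
Restriction to $Z$ induces a surjection $\Gamma(Z,\cV)^\vee\to H^0\DD(\cV)$.
\end{lemma}

\begin{proof}
By flatness, $R\Gamma(X,\cV)$ is represented by a finite complex of finitely generated free modules in degrees $\geq0$, whose reduction computes $H^*(P,\cV|_P)$. This gives the first two assertions. Modulo the augmentation ideal of $A$, the last map is dual to the injection $H^0(P,\cV|_P)\to\Gamma(C_I,\cV)$. It is therefore surjective by the graded Nakayama lemma.
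\end{proof}

\section{Proof of Theorem \ref{thm:relations}(1)}\label{sec:truncated}

Let $H$ act on the sheaf $\cF$ as follows, with Koszul signs determined by the degree of forms.
\begin{itemize}
\item $f\in A$ acts by multiplication.
\item $\psi_{f,a}$ acts by contraction with $\xi_f$ in the $a$-th factor $\cE$.
\item $\psi'_{f,a}$ acts by $df\wedge-$ in the $a$-th factor $\cE$.
\item $\varphi_f$ acts by the Lie derivative along $\xi_f$.
\end{itemize}
The $\xi_f$ commute with each other and annihilate $A$, so these operators commute in the graded sense. They also have the correct degrees.

Put $N=\Gamma(Z,\cF)$. Define $\tr:N\to A$ by pulling forms back along the unit section and taking the coefficient of $(df_1\wedge\dots\wedge df_l)^{\otimes g}$. This map has degree zero. Set
\[
\langle h,m\rangle=\tr(h\cdot m)\qquad\text{for }h\in H,\ m\in N .
\]
By (X3),
\[
N\otimes_A\C[\treg]=\bigoplus_{d\in\Lambda}z^dM,\qquad M=\C[\treg]\otimes\Big(\bigwedge[dx_k,d\log z_k]\Big)^{\otimes g}.
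\]
Let $\theta_{k,a}$ and $\theta'_{k,a}$ act on the $a$-th factor of $M$ by contraction with $z_k\partial/\partial z_k$ and by $dx_k\wedge-$, respectively. Then $M$ is free of rank one over $\C[\treg]\otimes\bigwedge[\theta,\theta']$, and $\tr$ pairs $M$ perfectly with this algebra.

\begin{prop}\label{prop:pairing}
The pairing gives an isomorphism $H\cong N^\vee$ of graded $A$-modules. If $m=\sum_dz^dm_d$, then
\begin{equation}\label{eq:pair}
\langle h,m\rangle=\sum_d\tr\big(\res_d(h)\cdot m_d\big).
\end{equation}
Both statements also hold in genus zero.
\end{prop}

\begin{proof}
The modules $H$ and $N^\vee$ are free and bounded below, so it is enough to check the first statement modulo the augmentation ideal of $A$. The bundle $\cF$ is equivariant for the vector group $C_I$. Hence
\[
N\otimes_A\C=\C[C_I]\otimes\cF_{y_I},
\]
where the $\varphi_{f_i}$ act on the first factor as a basis of the constant vector fields. The odd generators commute with translations and act on the second factor. Since the $df_i$ are a basis of the annihilator of the $\xi_{f_i}$, this factor is free of rank one over the exterior algebra on the odd generators. Its socle is spanned by $(df_1\wedge\dots\wedge df_l)^{\otimes g}$. The pairing is therefore perfect, by Taylor's theorem.

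For the second statement, note that $\xi_f=\sum_k\partial_kf\cdot z_k\partial/\partial z_k$. Its Lie derivative sends
\[
z^d\mapsto(\partial_df)z^d,\qquad dx_k\mapsto0,\qquad d\log z_k\mapsto\sum_m\partial_k\partial_mf\,dx_m .
\]
Comparison with \eqref{eq:res} shows that each generator of $H$ acts on $z^dM$ through $\res_d$. This gives \eqref{eq:pair}.
\end{proof}

For an equivariant coherent sheaf $\cV$, let $\chi(\cV)$ be the alternating sum of the Hilbert series of the cohomology modules of $\DD(\cE^{\otimes g}\otimes\cV)$. It is additive in short exact sequences.

\begin{prop}\label{prop:Euler}
For every type $(J,\nu)$,
\[
\chi\big(\cO_{X_J}(\fl\nu)\big)=t^{2\delta(J,\nu)}S(J,\nu).
\]
For dominant $\lambda\in\Lambda$, the series $\chi(\cO(\lambda))$ is the Poincar\'e series of $\cB^{\leq\lambda}$.
\end{prop}

\begin{proof}
Let $\lambda\in\Lambda\cap(\nu+V_J)$ be $L_J$-dominant. By Lemma \ref{lem:Langlands}, the set of $d\leq\lambda$ in $\Lambda\cap(\nu+V_J)$ is partitioned into the sets $\fl{\nu'}-\sum_{j\in J'}\N\alpha_j^\vee$, indexed by the finitely many refinements with $\nu'\leq\lambda$. List these sets in an order which refines the order on the $\nu'$. The same lemma shows that the union of any initial segment is closed downwards.

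Filter $\cO_{X_J}(\lambda)$ by assigning to each initial segment the sum of the subsheaves $\cO_{X_J}(d)$, with $d$ in its union. Locally these sums are monomial ideals in the equations of the $D_j$, $j\in J$. The quotient belonging to $\nu'$ is therefore
\[
\cO_{X_J}(\fl{\nu'})\Big/\sum_{j\in J\setminus J'}\cO_{X_J}(\fl{\nu'}-\alpha_j^\vee)=\cO_{X_{J'}}(\fl{\nu'}).
\]
It follows that
\begin{equation}\label{eq:filtration}
\chi(\cO_{X_J}(\lambda))=\sum_{\nu'\leq\lambda}\chi\big(\cO_{X_{J'}}(\fl{\nu'})\big).
\end{equation}

Take $\lambda=\fl\nu+2n\rho_J^\vee$ and let $n\to\infty$. By Lemma \ref{lem:free}(2), the left side converges coefficientwise to the Hilbert series of $\Gamma(Z_J,\cE^{\otimes g}(\fl\nu))^\vee$. By Lemmas \ref{lem:weights} and \ref{lem:free}(3), this series is
\[
t^{-2m_J+2gm_J+4\langle\rho-\rho_J,\nu\rangle}B_J=t^{2\delta(J,\nu)}B_J .
\]
Every refinement other than $(J,\nu)$ itself has $|J'|<|J|$. So comparison with \eqref{eq:AB} proves the first assertion by induction on $|J|$. The second assertion is then \eqref{eq:filtration} for $J=I$.
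\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relations}(1)]
Put $\lambda=\lambda_c+\kappa$. This is the largest element of $\Lambda$ which is $\leq\kappa$, and it is regular dominant for large $n$. Hence $\Lambda\cap\conv(W\lambda)=\Lambda\cap\conv(W\kappa)$. Also $\cB^{\leq\lambda}=\cB^{\leq\kappa}$, because $\nu\leq\kappa$ implies $\fl\nu\leq\lambda$, and then $\nu\leq\lambda$ by Lemma \ref{lem:Langlands}.

By Lemma \ref{lem:free}, the module $N_n=\Gamma(X,\cF(\kappa))$ is a free summand of $N$, and $\DD(\cF(\kappa))=N_n^\vee$. By (X3) and \eqref{eq:pair}, the kernel of $H=N^\vee\to N_n^\vee$ is $K_\kappa$. So $H/K_\kappa$ is free of finite rank, and by Proposition \ref{prop:Euler} it has the same Hilbert series as $H^*(\cB^{\leq\kappa})$.

The $T_\C$-bundles with degree in $\conv(W\kappa)$ lie in $\cB^{\leq\kappa}$. Hence $K_\kappa$ contains the kernel of the surjection $H\to H^*(\cB^{\leq\kappa})$. Equality of Hilbert series shows that the two ideals coincide.
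\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:equivariant} \& \ref{thm:relations}(2)}

The first step is a vanishing theorem on $X$.

\begin{prop}\label{prop:support}
The support of the $A$-module $H^i(X,\cF)$ has codimension at least $i$. Consequently $\DD(\cF)$ has cohomology only in degree zero.
\end{prop}

\begin{proof}
Let $x\in\ft$, and let $k$ be the rank of the system $\Phi_x$ of roots vanishing at $x$. The points with $k\geq i$ have codimension at least $i$. So it suffices to show that $H^i(X,\cF)$ vanishes near the image of $x$ for $i>k$.

Let $\fc'$ be the quotient by $W_x$ of the open subset of $\ft$ on which no root outside $\Phi_x$ vanishes. It is affine and \'etale over $\fc$. Let $\check L\subset\check G$ be the Levi subgroup determined by $\Phi_x$. A point of $\fc'$ above $v\in\fc$ determines a conjugate of $\check L$ whose Lie algebra contains $v$, and the centre of that conjugate centralizes $v$. Thus the connected centre $T_x$ of $\check L$, a torus of dimension $l-k$, acts over $\fc'$ on $X'=X\times_\fc\fc'$ and on $\cF$. It acts with finite stabilizers on the dense open set lying over $Z$.

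Let $F$ be a component of the fixed locus, and let $w_i$ be the character of $T_x$ on $\cO(-D_i)|_F$. If $w_i\neq0$, then $F\subset D_i$. The identity \eqref{eq:K} holds $T_x$-equivariantly with $q=1$, so $T_x$ acts trivially on $\Olog|_F$. This has two consequences:
\begin{enumerate}
\item the conormal weights of $F$ are exactly the non-zero $w_i$;
\item $T_x$ acts on $\cF|_F$ through the single character $\sum_i\epsilon_iw_i$.
\end{enumerate}
The conormal weights span the rational character space of $T_x$, since generic stabilizers are finite. So $F$ lies in at least $l-k$ of the $D_i$, and the fibres of $F\to\fc'$ have dimension at most $k$.

Choose a generic one-parameter subgroup of $T_x$, and regard the $w_i$ as integers. Filter $X'$ by its Bia\l ynicki-Birula strata. The cohomology of $\cF$ with supports in the stratum attracted to $F$ has a filtration, finite in each weight, by the order of vanishing along $F$ and the order of pole along the stratum; see \cite[\S2]{Te1}. Up to a shift by the codimension of the stratum, the graded terms are
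\[
H^*\Big(F,\ \cF\big(-\sum_{w_i>0}n_iD_i+\sum_{w_i<0}n_iD_i\big)\big|_F\Big),
\]
with $n_i\geq0$ in the first sum and $n_i\geq1$ in the second. Such a term has weight
\[
\sum_{w_i>0}(n_i+\epsilon_i)w_i+\sum_{w_i<0}(n_i-\epsilon_i)|w_i| .
\]
Since $0\leq\epsilon_i<1$, this is non-negative, and it is positive if some $w_i$ is negative.

So all weights in $H^*(X',\cF)$ are non-negative. Inverting the one-parameter subgroup shows that they are all zero. Only strata of codimension zero contribute to weight zero. Their contributions are coherent cohomology groups of $F$ without any shift, and these vanish above degree $k$. This proves the first assertion.

As $A$ is regular, it follows that $\Ext^j_A(H^i(X,\cF),A)=0$ for $j<i$. Hence $\DD(\cF)$ lies in degrees $\geq0$. It lies in degrees $\leq0$ by Lemma \ref{lem:onto}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:equivariant} and \ref{thm:relations}(2)]
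By Proposition \ref{prop:pairing}, Lemma \ref{lem:onto} and Section \ref{sec:AB}, there are surjections
\[
H\longrightarrow H^0\DD(\cF),\qquad H\longrightarrow H^*(\cB^{ss})=H^*_G(Y).
\]
Call their kernels $K'$ and $K''$. The two targets have the same Hilbert series, by Proposition \ref{prop:support} and by Proposition \ref{prop:Euler} for the type $(I,0)$. It is therefore enough to construct the operators $T_s$ and to prove that
\begin{equation}\label{eq:chain}
K'\ \subset\ \sum_kT_{s_k}K_\kappa\ \subset\ K''.
\end{equation}

Let $s=\sum_es_ez^e$ be a section of $\cO(\kappa)$. By (X3), only $e\in Q^\vee\cap\conv(W\kappa)$ occur. By Proposition \ref{prop:pairing} in genus zero,
\[
\sum_es_e\res_e(h)=\langle h,s\rangle\in A\qquad\text{for all }h\in H^{(0)}.
\]
So Lemma \ref{lem:Hecke} provides $T_s$. Together with Theorem \ref{thm:relations}(1), that lemma gives the second inclusion in \eqref{eq:chain}. Formula \eqref{eq:pair} gives $\langle T_sh,m\rangle=\langle h,sm\rangle$. Thus $T_s$ is unique, and it is the transpose of multiplication by $s$ on $N$.

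Since $s_1,\dots,s_r$ have no common zero, they define an exact sequence of equivariant vector bundles
\[
0\longrightarrow\cF\longrightarrow\cF(\kappa)^{\oplus r}\longrightarrow\mathcal Q\longrightarrow0,
\]
where grading shifts are suppressed. Sections over the affine variety $Z$ are free $A$-modules. So there is a commutative diagram with exact rows
\[
\begin{array}{ccccccc}
\Gamma(Z,\mathcal Q)^\vee&\longrightarrow&H^{\oplus r}&\xrightarrow{\ (T_{s_k})\ }&H&\longrightarrow&0\\
\downarrow&&\downarrow&&\downarrow\\
H^0\DD(\mathcal Q)&\longrightarrow&(H/K_\kappa)^{\oplus r}&\longrightarrow&H^0\DD(\cF).
\end{array}
\]
The left vertical map is surjective by Lemma \ref{lem:onto}. Given $h\in K'$, lift it to $H^{\oplus r}$. The image of the lift in $(H/K_\kappa)^{\oplus r}$ comes from $H^0\DD(\mathcal Q)$, and hence from $\Gamma(Z,\mathcal Q)^\vee$. Subtracting gives a lift of $h$ which lies in $K_\kappa^{\oplus r}$. This proves the first inclusion in \eqref{eq:chain}.
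\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Semistable bundles of type $c$ with a frame at $p$ form a smooth $G_\C$-variety \cite[\S9]{Si}, whose quotient stack is $\cB^{ss}$. This variety has the homotopy type of $Y$, since both are the homotopy fibre of $\cB^{ss}\to BG$. Its equivariant cohomology is generated by K\"unneth components of characteristic classes, so its Hodge structure is pure.

Franz and Weber \cite{FW} proved that the Eilenberg--Moore spectral sequence degenerates for an action of a connected algebraic group with pure equivariant cohomology. Hence
\[
H^n(Y)\cong\bigoplus_i\Tor_i^A(H_G^*(Y),\C)_{n+i}.
\]
By Theorem \ref{thm:equivariant} and Lemma \ref{lem:onto},
\begin{equation}\label{eq:Tor}
\Tor_i^A(H^*_G(Y),\C)\cong H^i(P,\cF|_P)^* .
\end{equation}
Dualizing completes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:growth} \& \ref{thm:vanishing}}

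\begin{proof}[Proof of Theorem \ref{thm:growth}]
The group $\pi_1(G)$ is finite and $Y$ is non-empty, so it suffices to fix $c$ and consider large $g$.

\emph{Upper bound.} Call a bounded complex $\mathcal G$ of coherent sheaves on $P$ \emph{small} if
\[
\dim H^*(P,\mathcal G\otimes\cE^{\otimes g})=O(g^{l/2}4^{lg}).
\]
If two terms of an exact triangle are small, so is the third. We show that every complex is small, by induction on the dimension of its support.

Let $P'\subset P$ be an irreducible closed subvariety. Choose a birational map $u:P''\to P'$ from a smooth projective variety, such that $u^*\Olog$ has a complete flag of subbundles. One obtains it by resolving the closure of a rational section of the flag bundle. Let $\cL_1,\dots,\cL_{2l}$ be the successive quotients. Then $u^*\cE^{\otimes g}$ is filtered by the line bundles $\bigotimes_k\cL_k^{m_k}$, with multiplicities $\prod_k\binom g{m_k}$.

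By Lemma \ref{lem:weights}, the product of the $\cL_k$ is trivial. So we may replace each $m_k$ by $m_k-\fl{g/2}$. The standard polynomial bound for the cohomology of line bundles on a projective variety of dimension at most $l$ now gives, for any fixed line bundle $\cL$ on $P'$,
\[
\dim H^*\big(P'',u^*(\cL\otimes\cE^{\otimes g})\big)\leq C\sum_{m_1,\dots,m_{2l}}\prod_k\binom g{m_k}\Big(1+\sum_k|m_k-g/2|\Big)^{l}.
\]
The $l$-th absolute central moment of a binomial distribution with $g$ trials is $O(g^{l/2})$. Hence $Ru_*u^*\cL$ is small.

The cone of $\cL\to Ru_*u^*\cL$ has smaller support, so $\cL$ is small by induction. Every coherent sheaf on $P'$ receives a generically bijective map from a sum of line bundles, so it is small too. Every coherent sheaf on $P$ is filtered by sheaves on irreducible subvarieties of its support, which completes the induction. Now take $\mathcal G=\cO(\lambda_c)|_P$ and apply Theorem \ref{thm:main}.

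\emph{Lower bound.} Put
\[
E_g(t)=\sum_{i,k}(-1)^i\dim H^i(P,\cF|_P)_k\;t^{k+g\dim G}.
\]
Then $|E_g(t)|\leq\dim H_*(Y)$ whenever $|t|=1$. The variety $P$ is cut out of $X$ by the regular sequence $f_1,\dots,f_l$. So the fixed point formula and \eqref{eq:fibre} give
\[
E_g(t)=\sum_{J\subset I}t^{-4\langle\rho-\rho_J,\lambda_c\rangle}\,\frac{\prod_i(1-t^{2d_i})}{\prod_w(1-t^w)}\,\prod_i\big(2+t^{2d_i^J-1}+t^{1-2d_i^J}\big)^g,
\]
where $w$ runs over the $2l$ non-zero weights of $\Omega^1_X$ at $y_J$.

Put $t=\exp(\sqrt{-1}\,y/\sqrt g)$ with $y>0$ fixed. As $g\to\infty$,
\[
\frac{|E_g(t)|}{g^{l/2}4^{lg}}\longrightarrow y^{-l}\,\Big|\sum_Jr_J\exp\Big(-\frac{y^2}4\sum_i(2d_i^J-1)^2\Big)\Big|,\qquad r_J=\frac{\prod_i2d_i}{\prod_ww}\neq0 .
\]
The term $J=\emptyset$ decays strictly more slowly in $y$ than all the others. So the limit is positive for large $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
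By \eqref{eq:Tor} for $i=0$, it suffices to show that every non-zero homogeneous section of $\cF|_P$ has degree at least $-g(\dim G+l)$. Since $P$ is reduced and irreducible, such a section has a non-zero leading term at $y_\emptyset$. By Lemma \ref{lem:weights}, the local coordinates on $X$ at $y_\emptyset$ have positive weights, namely $2$ and $4$. By the same lemma, the lowest degree in the fibre of $\cF$ at $y_\emptyset$ is
\[
-g(\dim G+l)-4\langle\rho,\lambda_c\rangle\ \geq\ -g(\dim G+l).\qedhere
\]
\end{proof}

\section{The examples of $SU(2)$ and $SO(3)$}\label{sec:SU2}

For $l=1$ we have $X=\mathbb A^1\times\mathbb P^1$, with coordinates $f$ and $u$ of weights $4$ and $2$. The divisor $D$ is $\{u^2=f\}$, and $P=\{f=0\}$. The fixed points are $y_\emptyset$ at $u=0$ and $y_I$ at $u=\infty$.

As a section of $\Olog|_P$, the form $df$ has a single simple zero, at $y_\emptyset$. Hence $\Olog|_P=\cL\oplus\cL^{-1}$ with $\cL\cong\cO_{\mathbb P^1}(1)$. Before the shift by $\dim G$, the fibres of $\cL$ at $y_\emptyset$ and $y_I$ have degrees $1$ and $3$. Up to a shift by $-3g$,
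\[
\cE^{\otimes g}|_P=\bigoplus_{k=-g}^g(\cL^k)^{\oplus\binom{2g}{g-k}} .
\]
Suppose a line bundle has degree $a$ at $y_\emptyset$ and $b$ at $y_I$. Then its $H^0$ lies in degrees $a,a+2,\dots,b$, and its $H^1$ lies in degrees $b+2,b+4,\dots,a-2$.

Write $[k]=1+t^2+\dots+t^{2k-2}$. By Theorem \ref{thm:main}, the Poincar\'e polynomial of $\Hom(\pi_g,SU(2))$ is
\[
\sum_{k=0}^g\binom{2g}{g-k}t^{3g-3k}[k+1]+\sum_{k=2}^g\binom{2g}{g-k}t^{3g+k+1}[k-1].
\]
For $g=1$ this is $1+t^2+2t^3$, in agreement with \cite{AC}.

For the non-trivial component of $\Hom(\pi_g,SO(3))$, the bundle $\cO(\lambda_c)$ has degree $2$ at $y_\emptyset$ and $0$ at $y_I$. The Poincar\'e polynomial is
\[
\sum_{k=1}^g\binom{2g}{g-k}\big(t^{3g-3k}+t^{3g+k-1}\big)[k].
\]
This is the case studied by Newstead \cite{Ne}. The total Betti number is $g\binom{2g}g\sim\sqrt{g/\pi}\;4^g$, which illustrates Theorem \ref{thm:growth}.

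\section{The cases of $U(n)$ and $PU(n)$}\label{sec:unitary}

Let $G'$ be any compact connected Lie group, with adjoint group $G$ and centre of dimension $z$. A component $Y'$ of $\Hom(\pi_g,G')$ is a finite cover of $Y\times(S^1)^{2gz}$, for a component $Y$ of $\Hom(\pi_g,G)$. The covering is injective on equivariant cohomology by the transfer. It is surjective because the Atiyah--Bott classes generate. By the Eilenberg--Moore spectral sequence it is then an isomorphism on ordinary cohomology, so
\[
H_*(Y')\cong H_*(Y)\otimes H_*\big((S^1)^{2gz}\big).
\]
Thus Theorem \ref{thm:main} covers all compact connected groups, in particular $U(n)$.

For $G=PU(n)$, the variety $P$ consists of the complete flags $F_\bullet$ in $\C^n$ with $n_-F_i\subset F_{i+1}$ for all $i$. For bundles of degree $d$, the number $\epsilon_i$ is the fractional part of $id/n$. Suppose that $d$ is prime to $n$, and let $M_{n,d}$ be the moduli space of stable bundles of rank $n$ with fixed determinant of degree $d$. Then $H_G^*(Y)=H^*(M_{n,d})$ by \cite{AB}. This is an $A$-module of finite length, so Theorems \ref{thm:equivariant} and \ref{thm:vanishing}, with local duality, give the following.

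\begin{cor}
If $n$ and $d$ are coprime, then $H^i(X,\cF)=0$ for $i\neq n-1$, and
\[
H^{n-1}(X,\cF)\cong H_{-*}(M_{n,d};\C)
\]
up to a shift of grading. Every class in $H^*(M_{n,d};\C)$ of degree greater than $g(n^2+n-2)$ lies in the ideal generated by the characteristic classes of positive degree of the universal projective bundle on $M_{n,d}\times\{p\}$.
\end{cor}

\begin{thebibliography}{99}

\bibitem{AC} A. Adem and F. R. Cohen, \emph{Commuting elements and spaces of homomorphisms}, Math. Ann. 338 (2007).

\bibitem{AB} M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983).

\bibitem{Baird} T. Baird, \emph{Cohomology of the space of commuting $n$-tuples in a compact Lie group}, Algebr. Geom. Topol. 7 (2007).

\bibitem{Bal1} A. B\u alibanu, \emph{The Peterson variety and the wonderful compactification}, Represent. Theory 21 (2017).

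\bibitem{Bal2} A. B\u alibanu, \emph{The partial compactification of the universal centralizer}, Selecta Math. 29 (2023).

\bibitem{BFM} R. Bezrukavnikov, M. Finkelberg and I. Mirkovi\'c, \emph{Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices}, Compos. Math. 141 (2005).

\bibitem{CLM} S. Cappell, R. Lee and E. Miller, \emph{The action of the Torelli group on the homology of representation spaces is nontrivial}, Topology 39 (2000).

\bibitem{CS} F. R. Cohen and M. Stafa, \emph{On spaces of commuting elements in Lie groups}, with an appendix by V. Reiner, Math. Proc. Cambridge Philos. Soc. 161 (2016).

\bibitem{DPS} F. De Mari, C. Procesi and M. Shayman, \emph{Hessenberg varieties}, Trans. Amer. Math. Soc. 332 (1992).

\bibitem{DG} V. Drinfeld and D. Gaitsgory, \emph{Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Camb. J. Math. 3 (2015).

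\bibitem{EK} R. Earl and F. Kirwan, \emph{Complete sets of relations in the cohomology rings of moduli spaces of holomorphic bundles and parabolic bundles over a Riemann surface}, Proc. London Math. Soc. 89 (2004).

\bibitem{FLTZ} B. Fang, C.-C. M. Liu, D. Treumann and E. Zaslow, \emph{A categorification of Morelli's theorem}, Invent. Math. 186 (2011).

\bibitem{FW} M. Franz and A. Weber, \emph{Weights in cohomology and the Eilenberg--Moore spectral sequence}, Ann. Inst. Fourier 55 (2005).

\bibitem{Gr} S. Gritschacher, \emph{The equivariant cohomology ring of the representation variety $\Hom(\Z^2,GL_n(\C))$}, arXiv:2601.00683.

\bibitem{GH} S. Gritschacher and C. Hone, \emph{Torsion primes for spaces of commuting elements in Lie groups}, arXiv:2608.21191.

\bibitem{HS} J. Heinloth and A. Schmitt, \emph{The cohomology rings of moduli stacks of principal bundles over curves}, Doc. Math. 15 (2010).

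\bibitem{JK} L. Jeffrey and F. Kirwan, \emph{Intersection theory on moduli spaces of holomorphic bundles of arbitrary rank on a Riemann surface}, Ann. of Math. 148 (1998).

\bibitem{Ki} F. Kirwan, \emph{The cohomology rings of moduli spaces of bundles over Riemann surfaces}, J. Amer. Math. Soc. 5 (1992).

\bibitem{Ko59} B. Kostant, \emph{The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}, Amer. J. Math. 81 (1959).

\bibitem{Ko63} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).

\bibitem{Ko96} B. Kostant, \emph{Flag manifold quantum cohomology, the Toda lattice, and the representation with highest weight $\rho$}, Selecta Math. 2 (1996).

\bibitem{LR} G. Laumon and M. Rapoport, \emph{The Langlands lemma and the Betti numbers of stacks of $G$-bundles on a curve}, Internat. J. Math. 7 (1996).

\bibitem{Ne} P. E. Newstead, \emph{Topological properties of some spaces of stable bundles}, Topology 6 (1967).

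\bibitem{PS} A. Pressley and G. Segal, \emph{Loop groups}, Oxford University Press, 1986.

\bibitem{Ra} J. R\aa de, \emph{On the Yang--Mills heat equation in two and three dimensions}, J. Reine Angew. Math. 431 (1992).

\bibitem{RS} D. Ramras and M. Stafa, \emph{Hilbert--Poincar\'e series for spaces of commuting elements in Lie groups}, Math. Z. 292 (2019).

\bibitem{RW} L. Rozansky and E. Witten, \emph{Hyper-K\"ahler geometry and invariants of three-manifolds}, Selecta Math. 3 (1997).

\bibitem{Si} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).

\bibitem{Te1} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).

\bibitem{Te2} C. Teleman, \emph{Gauge theory and mirror symmetry}, Proceedings of the International Congress of Mathematicians, Seoul, 2014.

\end{thebibliography}

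\end{document}
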